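\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\size}{size}
\newcommand{\D}{\mathcal D}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
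\numberwithin{equation}{section}

\title{The Tame--Wild Dichotomy for Generic Modules over Artin Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Drozd proved that a finite-dimensional algebra over an algebraically closed field is either tame or wild. Later, Crawley-Boevey restated this theorem in terms of generic modules and conjectured that, in this form, it holds for every Artin algebra. In this article, we prove the conjecture: an Artin algebra is either generically tame or generically wild, and not both. The centre may have finite or imperfect residue fields and need not contain a field. Moreover, in the tame case, the endomorphism ring of every generic module is, modulo its radical, finite-dimensional over a function field in one variable. As an application, we show that generic tameness is invariant under separable algebraic field extensions.
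\end{abstract}
\maketitle

\section{Introduction}
Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field. Drozd's theorem \cite{Drozd}, see also \cite{CB88}, states that either the indecomposable $\Lambda$-modules of each dimension lie in finitely many one-parameter families, or their classification contains that of pairs of matrices up to simultaneous conjugation. Over the same fields, analogous results are known for Cohen--Macaulay modules in dimension one \cite{DG} and for derived categories \cite{BD}.

In \cite{CB91b}, Crawley-Boevey found a formulation which does not mention a base field. A module is called generic if it is indecomposable and of infinite length, but has finite length over its endomorphism ring. The latter length is its endolength. A ring is generically tame if it has only finitely many generic modules of each endolength, and generically wild if the endomorphism ring of some generic module satisfies no polynomial identity. Crawley-Boevey showed that over algebraically closed fields these notions agree with tameness and wildness. He conjectured that every Artin algebra has exactly one of the two properties, see \cite{CB91b, CB92}.

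For hereditary algebras, the conjecture follows from \cite{DR, Ri76, Ri79, BGL, CB92}. Over perfect fields, Bautista, P\'erez and Salmer\'on \cite{BPS} parametrized the indecomposable modules of generically tame algebras, and the behaviour of generic modules under field extensions was studied by Kasjan \cite{Kasjan} and P\'erez \cite{Perez}. As far as we know, the conjecture itself has remained open. It cannot be reduced to Drozd's theorem by extending scalars. For example, if $k=\mathbb F_3(a,b)$, then the field $k(a^{1/3},b^{1/3})$ becomes the wild algebra $\overline k[x,y]/(x^3,y^3)$ over $\overline k$, and an algebra over $\mathbb Z/p^n$ need not have a base field at all. The aim of this article is to prove the conjecture in general.

\begin{theorem*}[Theorem \ref{thm_main}]
For an Artin algebra $\Lambda$, the following are equivalent:
\begin{enumerate}
\item $\Lambda$ is generically tame.
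\item $\Lambda$ is not generically wild.
\item For every generic $\Lambda$-module $G$, the division ring $\End(G)/\rad\End(G)$ is isomorphic to the endomorphism ring of the generic module of a tame hereditary algebra.
\end{enumerate}
\end{theorem*}

The division rings in (3) are finite-dimensional over their centres, which are function fields in one variable.

Part of the proof has a parallel in the theorem of Rodriguez Rasmussen \cite{RR} that basic regular exact Borel subalgebras are unique up to inner automorphism. There, modules are written as twisted modules over an A-infinity algebra, and this algebra is compared with a truncation whose degree zero part is semisimple. Regularity says that the comparison is bijective on extension groups, and this forces uniqueness up to conjugation. We borrow the language of twisted modules and regularity, although no result of \cite{RR} is needed. Since the Wedderburn--Malcev theorem fails for Artin algebras, our comparison is with a quotient, which we call the top. Regular lifts of objects from the top turn out to be unique up to conjugation, and they split off as direct summands (Proposition \ref{prop_split}). The main step is to show that, in the absence of wildness, almost all members of a one-parameter family in the top have regular lifts (Theorem \ref{thm_regular}).

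Our twisted modules and their reductions are Crawley-Boevey's lift categories \cite{CB93, CB92} in different notation. The wild configuration in Lemma \ref{lemma_star} is modelled on the critical bocses of \cite{Drozd, CB88} and on the wildness of the invariant subspace problem, see \cite{RS}. Two features differ from the classical reduction algorithm. First, a family is discarded as soon as it appears, so that every reduction takes place over an Artin algebra. Second, we use a Loewy length in place of the usual quadratic norm. This makes the algorithm terminate for bounded endolength, even if the division rings involved keep growing.

The article is organized as follows. Sections \ref{sec_notation} and \ref{sec_prelim} contain notation and the results which we quote. In Section \ref{sec_twisted}, we introduce twisted modules, and in Section \ref{sec_reduction}, we treat reductions and the wild case. Regular twisted modules are studied in Section \ref{sec_regular} and constructed in Section \ref{sec_families}. In Section \ref{sec_proof}, we prove the main theorem, and in Section \ref{sec_fields}, we apply it to field extensions.

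\section{Notation}\label{sec_notation}
Throughout, $W$ is a commutative local artinian ring with maximal ideal $\m$ and residue field $k$, and $\otimes=\otimes_W$. An Artin $W$-algebra is a $W$-algebra which is finitely generated as a $W$-module. Every Artin algebra is a finite product of such algebras, for various $W$. Over an Artin algebra, flat modules are projective, and hence so are products and filtered colimits of projective modules.

Modules are right modules and need not be finitely generated. We write $\Add Z$ for the summands of direct sums of copies of $Z$. A PI ring is a ring satisfying a polynomial identity.

We denote by $F=W(t)$ the localization of $W[t]$ at $\m W[t]$. It is a local artinian ring with residue field $k(t)$, and it is free over $W$. If $R$ is an Artin $W$-algebra with radical $J$, then $R\otimes F$ has radical $J\otimes F$. An $R\otimes F$-module which is projective over $R$ is projective, because
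\[
\Tor_1^{R\otimes F}(-,R/J\otimes F)=\Tor_1^R(-,R/J).
\]

\section{Preliminaries}\label{sec_prelim}
We use the following structure theorem for modules of finite endolength over an arbitrary ring.

\begin{theorem}[\cite{CB92}]\label{thm_endofinite}
A module $V$ of finite endolength is a direct sum of copies of finitely many indecomposable modules with local endomorphism rings. Their endolengths are at most that of $V$, and $\rad\End(V)$ is nilpotent. If $V=V'\oplus V''$ and the two parts have no indecomposable summand in common, then all homomorphisms between them lie in $\rad\End(V)$.
\end{theorem}

A connected finite-dimensional hereditary $k$-algebra is of finite, tame or wild type according as its valued graph is Dynkin, Euclidean or neither. In particular, it is wild if the graph is a star with five arms.

\begin{theorem}\label{thm_hereditary}
Let $A$ be a connected finite-dimensional hereditary $k$-algebra.
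\begin{enumerate}
\item If $A$ is of finite type, then it has finitely many indecomposable modules, and none of them is generic \cite{DR, CB92}.
\item If $A$ is wild, then there are a finite field extension $K/k$ and a $K\langle x,y\rangle$-$A$-bimodule $T$, free of finite rank over $K\langle x,y\rangle$, such that
\[
-\otimes_{K\langle x,y\rangle}T:\Mod K\langle x,y\rangle\to\Mod A
\]
is fully faithful \cite[Section 8]{CB92}, see also \cite{Ri76}.
\item If $A$ is tame, then each finite-dimensional indecomposable module is preprojective, preinjective or belongs to a tube. There are no non-zero maps between different tubes, from tubes to preprojective modules, or from preinjective modules to tubes \cite{DR, Ri76}. There is exactly one generic module $H$ \cite{Ri79, CB92}.
\item If $A$ is tame, then the universal localization of $A$ at a finite non-empty set of tubes is a ring epimorphism $A\to\Gamma$ to a classical hereditary order. The indecomposable $\Gamma$-modules of finite length are the modules in the remaining tubes, and $H$ is the simple module over the simple artinian quotient ring of $\Gamma$ \cite{CB91a}, see also \cite{BGL}.
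\end{enumerate}
\end{theorem}

In (4), $\Gamma$ is a finitely generated $k$-algebra which is finite over its centre, a Dedekind domain. By the Artin--Tate lemma and Noether normalization, $\Gamma$ is free of finite rank over a central subring $k[t]$.

In the tame case, only finitely many preprojective and preinjective indecomposables, and finitely many members of each tube, have endolength below a given bound. Indeed, in each of these classes the division rings $\End/\rad$ have bounded dimension, and there are finitely many modules of each dimension.

\section{Twisted Modules over Two-term dg-algebras}\label{sec_twisted}
In this section, we introduce the categories in which the proof takes place. Our dg-algebras are concentrated in degrees zero and one, so there is no Maurer--Cartan equation. Unlike in \cite{RR}, no triangularity is imposed.

\begin{definition}
A \emph{two-term dg-algebra} $\D=(R,M,d)$ consists of an Artin $W$-algebra $R$, an $R$-bimodule $M$ which is $W$-central and of finite length over $W$, and a $W$-linear derivation $d:R\to M$.

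A \emph{twisted module} $X=(P_X,\nabla_X)$ is a projective $R$-module $P_X$ with a \emph{connection}, that is, an additive map $\nabla_X:P_X\to P_X\otimes_RM$ such that $\nabla_X(pr)=\nabla_X(p)r+p\otimes dr$. It is \emph{finite} if $P_X$ is finitely generated. For twisted modules $X,Y$, we have the complex
\[
C^0(X,Y)=\Hom_R(P_X,P_Y)\xrightarrow{\ d\ }C^1(X,Y)=\Hom_R(P_X,P_Y\otimes_RM)
\]
with $d\varphi=\nabla_Y\varphi-(\varphi\otimes1)\nabla_X$. The elements of its kernel are the \emph{morphisms}, and those of its image are the \emph{boundaries}. We denote the resulting category by $\Tw\D$.
\end{definition}

We abbreviate $\varphi\otimes 1$ to $\varphi$, so that $d(\psi\varphi)=(d\psi)\varphi+\psi\, d\varphi$. If $\pi:P_X\to P'$ and $\iota:P'\to P_X$ satisfy $\pi\iota=1$, then $\pi\nabla_X\iota$ is a connection on $P'$, called the \emph{compression} of $\nabla_X$. Since $(R,d)$ is a twisted module, every projective module has a connection. If $X\to Y$ is a morphism which is split injective on the underlying modules, we call $X$ a \emph{submodule} of $Y$. If it is surjective, we call $Y$ a \emph{quotient} of $X$.

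For a sub-bimodule $N\subseteq M$, we write $\D/N=(R,M/N,d)$ and
\[
C_N(X,Y)=\Hom_R(P_X,P_Y\otimes_RN)\subseteq C^1(X,Y).
\]
We always put
\[
J=\rad R,\qquad L=JM+MJ+dJ,\qquad C_J(X,Y)=\Hom_R(P_X,P_YJ)\subseteq C^0(X,Y).
\]
Then $L$ is a sub-bimodule. We call the elements of $C_J$ \emph{small}. They satisfy
\begin{equation}\label{eq_small}
C_J\,C_N\subseteq C_{JN},\qquad C_N\,C_J\subseteq C_{NJ},\qquad dC_J\subseteq C_L.
\end{equation}
The \emph{Loewy length} $\ell(\D)$ is the least $i$ such that $\sum_{a+b=i}J^aMJ^b=0$.

\begin{definition}
The \emph{top} of $\D$ is $\overline\D=(R/J,M/L,d)$. The top $\overline X$ of a twisted module $X$ is $P_X/P_XJ$ with the induced connection, and $X$ is called a \emph{lift} of $\overline X$.
\end{definition}

If $U$ is a $W$-algebra which is free over $W$, then the same definitions apply to $(R\otimes U,M\otimes U,d\otimes1)$. We speak of twisted modules \emph{over $U$}. Here $C_J$, $C_N$ and tops are formed with $J\otimes U$, $N\otimes U$ and $L\otimes U$. Forgetting the action of $U$ gives an object of $\Tw\D$.

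\begin{lemma}\label{lemma_basic}\leavevmode
\begin{enumerate}
\item Every twisted module for $\D/N$, and for $(R/J,M/N,d)$ if $N\supseteq L$, lifts to $\D$.
\item A map $\varphi\in C^0(X,Y)$ is split injective, respectively surjective, if and only if the induced map $\overline\varphi$ of tops is. Moreover, $\overline\varphi$ is a morphism if and only if $d\varphi\in C_L(X,Y)$.
\item If $\ell(\D)\leq1$, then $C_L(X,Y)=dC_J(X,Y)$. In particular, every morphism of tops lifts to a morphism.
\end{enumerate}
The same holds over $U$.
\end{lemma}
\begin{proof}
Projective modules lift modulo the nilpotent ideal $J$. Two connections differ by a linear map, and linear maps lift by projectivity. This proves (1). Part (2) follows from the nilpotency of $J$ and the definitions. In (3), $d:J\to L$ is a surjective bimodule map, and $d\varphi=(1\otimes d)\varphi$ for every $\varphi:P_X\to P_Y\otimes_RJ$. Since $P_X$ is projective, the claim follows.
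\end{proof}

Let $\eps\in R$ be an idempotent such that $\eps R$ is a basic projective generator. We define $\size(X)$ as the length of $(P_X/P_XJ)\eps$ over $\End(X)$. The lengths of $P_X$ and $P_X\otimes_RM$ over $\End(X)$ are bounded by a constant multiple of $\size(X)$. We call $X$ \emph{generic} if it is indecomposable, of finite size and not finite.

Theorem \ref{thm_endofinite} applies to twisted modules of finite size. To see this, view $X$ as a representation of a quiver with the two spaces $P_X$ and $P_X\otimes_RM$, whose arrows are $\nabla_X$ and the maps $p\mapsto pr$ and $p\mapsto p\otimes m$. This embeds $\Tw\D$ into a module category as a full subcategory closed under direct sums and summands.

\begin{lemma}\label{lemma_presentations}
For every Artin $W$-algebra $\Lambda$, there are a two-term dg-algebra $\D_\Lambda$ and a bijection between the isomorphism classes of generic $\Lambda$-modules $G$ and of generic twisted modules $X$. Under this bijection, $\End(G)$ is the quotient of $\End(X)$ by a nilpotent ideal, and endolength and size are bounded by constant multiples of each other.
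\end{lemma}
\begin{proof}
Take $R=\Lambda\times\Lambda$, $M=\Lambda$ and $d=0$, with one factor acting on each side of $M$. Then twisted modules are maps $u:P_1\to P_0$ of projective $\Lambda$-modules. Each of these is the direct sum of a minimal projective presentation, an isomorphism and a map $P\to0$. The indecomposable objects of the last two kinds are finite.

Let $X$ be the minimal presentation of $G$. Then $\End(X)\to\End(G)$ is onto. Its kernel is nilpotent, because the image and the kernel of $u$ lie in the radicals of $P_0$ and $P_1$. The tops of $P_0$ and $P_1$ are $\Tor_i^\Lambda(G,\Lambda/\rad\Lambda)$ for $i=0,1$. As $\End(G)$-modules, these are subquotients of a fixed power of $G$. Conversely, $G$ is a quotient of $P_0$. The assertions follow.
\end{proof}

\begin{remark}\label{remark_dual}
If $X$ is finite, then $\Hom_R(P_X,R)$, with the differential of $C^\bullet(X,(R,d))$ as connection, is a finite twisted module $X^\vee$ for $\D^{\op}$. This is a duality. It identifies $C^\bullet(X,Y)$ with $C^\bullet(Y^\vee,X^\vee)$, compatibly with $C_J$, $C_N$ and tops. The same holds over any commutative $U$.
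\end{remark}

\section{Reductions and Wildness}\label{sec_reduction}
In this section, we recall the reduction of \cite{CB93} and use it to define wildness by a condition on finite objects.

\begin{definition}
Let $N\subseteq M$ be a sub-bimodule and let $Z$ be a finite twisted module. The \emph{reduction} of $\D$ at $(N,Z)$ is $\D'=(R',M',d)$, where
\[
M'=C_N(Z,Z),\qquad R'=\{\varphi\in C^0(Z,Z):d\varphi\in M'\}.
\]
Thus $R'$ is the endomorphism ring of $Z$ in $\Tw(\D/N)$.
\end{definition}

\begin{proposition}\label{prop_reduction}
The functor $\Phi:\Tw\D'\to\Tw\D$ given by
\[
(P',\nabla')\mapsto(P'\otimes_{R'}P_Z,\ \nabla'\otimes1+1\otimes\nabla_Z)
\]
is fully faithful, and it preserves and reflects finiteness. Its essential image consists of the objects whose image in $\Tw(\D/N)$ lies in $\Add Z$.

Let $Z_1,\dots,Z_r$ represent the indecomposable summands of $Z$ in $\Tw(\D/N)$, with idempotents $e_j\in R'$. For $X'=(P',\nabla')$, let $n_j$ be the length of $(P'/P'\rad R')e_j$ over $\End(X')$. Then
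\begin{equation}\label{eq_size}
\size(X')=\sum_jn_j,\qquad\size(\Phi X')=\sum_jn_j\size(Z_j).
\end{equation}
\end{proposition}
\begin{proof}
If $P'$ is free, then $\Phi X'$ is a direct sum of copies of $Z$, with the connection changed by a column-finite matrix $w$ over $M'$. A morphism between two such objects is a column-finite matrix $\varphi$ over $C^0(Z,Z)$ with $d\varphi=\varphi w-w'\varphi$. The right-hand side has entries in $M'$, so $\varphi$ has entries in $R'$. Every object is a summand of one with $P'$ free. Hence $\Phi$ is fully faithful.

An object which lies in $\Add Z$ modulo $N$ becomes one of the above form after adding a lift of a complement. Since idempotents split, this determines the essential image.

The simple module at $e_j$ has multiplicity $\size(Z_j)\geq1$ in the left $R'$-module $(P_Z/P_ZJ)\eps$. Tensoring a composition series with the flat module $P'$ gives \eqref{eq_size} and the statement on finiteness.
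\end{proof}

If $R$ is semisimple, then $\Tw\D$ is a $k$-linear abelian category, and $\Ext^1(X,Y)$ is the cokernel of $d:C^0(X,Y)\to C^1(X,Y)$. In this case, we call $\D$ \emph{strictly wild} if there is a fully faithful exact $k$-linear functor from $\modu A$ to finite twisted modules, for some wild hereditary algebra $A$.

\begin{definition}
A two-term dg-algebra is \emph{wild} if a finite, possibly empty, sequence of reductions leads to some $(R',M',d)$ which has a strictly wild quotient of the form $(R'/\rad R',M'/N',d)$.
\end{definition}

\begin{remark}\label{remark_wild}
If $\D$ is not wild, then neither are its reductions, nor $\D^{\op}$, nor any $\D/N$. For $\D^{\op}$, this follows from Remark \ref{remark_dual}. For $\D/N$, note that its reduction at $(N'/N,Z)$ is the quotient by $C_N(Z,Z)$ of the reduction of $\D$ at $N'$ and a lift of $Z$.
\end{remark}

\begin{proposition}\label{prop_wild}
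If $\D$ is wild, then it has infinitely many generic twisted modules of bounded size, as well as a generic twisted module whose endomorphism ring is not PI.
\end{proposition}
\begin{proof}
By Proposition \ref{prop_reduction}, we may assume that $\D$ itself has a strictly wild quotient $\D_0=(R/J,M/N,d)$. The functor $\modu A\to\Tw\D_0$ is a tensor functor. It remains fully faithful on $\Mod A$, since $\Hom(X,-)$ commutes with filtered colimits for finite $X$. By Theorem \ref{thm_hereditary}(2), we obtain a fully faithful functor
\[
\Psi:\Mod K\langle x,y\rangle\to\Tw\D_0
\]
such that the vector space underlying $\Psi(V)$ is naturally a fixed finite power of $V$.

For $c\geq1$, let $V_c=K(t)$, where $x$ and $y$ act as $t$ and $t^c$. These modules are indecomposable and pairwise non-isomorphic. Each $\Psi(V_c)$ is finitely generated over the semisimple ring $R/J\otimes F$, so it lifts to a finite twisted module over $F$. In $\Tw\D$, these lifts are pairwise non-isomorphic, indecomposable and not finite. Their size is bounded by $\dim_{k(t)}\Psi(V_c)$, which does not depend on $c$.

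Next, let $W'$ be the localization of $W[y_i:i\in\mathbb Z]$ at the ideal generated by $\m$. Let $U=W'((x;\sigma))$ be the ring of skew Laurent series for $\sigma(y_i)=y_{i+1}$. It is free over $W$, and $\Delta=U/\m U$ is a division ring with centre $k$. Hence $R/J\otimes_k\Delta^{\op}$ is semisimple. The subalgebra $\Delta_0\subseteq\Delta$ generated by $x$ and $y_0$ is not PI, because $x$ and $y_0x$ generate a free algebra.

Let $V=\Delta\otimes_kK$, where $x$ and $y$ act by right multiplication with $x$ and $y_0$. Using the left action of $\Delta$, we lift $\Psi(V)$ to a finite twisted module over $U^{\op}$. This lift has finite size in $\Tw\D$, so it has an indecomposable summand $X$. The image of $X$ in $\Tw\D_0$ is $\Psi(V')$ for a non-zero summand $V'$ of $V$. Thus $V'$ is a module of finite length over $\End(X)$, with a commuting faithful action of $\Delta_0$.

Over a PI ring, a module of finite length has a PI endomorphism ring. Indeed, this holds for semisimple modules by Kaplansky's theorem, and the endomorphisms acting as zero on all socle layers form a nilpotent ideal. Therefore $\End(X)$ is not PI. In particular, $X$ is not finite.
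\end{proof}

We now describe the top in the remaining case.

\begin{proposition}\label{prop_top}
Suppose that $\D$ is not wild. Then there are finitely many prime hereditary rings $\Gamma$, each free of finite rank over a central subring $k[t,h^{-1}]$, and fully faithful exact functors $\Mod\Gamma\to\Tw\overline\D$ preserving direct sums, with the following properties.
\begin{enumerate}
\item The generic objects of $\Tw\overline\D$ are the simple modules $H$ of the rings $\Gamma\otimes_{k[t]}k(t)$. Each $\End(H)$ is the endomorphism ring of the generic module of a tame hereditary algebra.
\item For each $n$, all but finitely many finite indecomposable objects of size at most $n$ are modules over one of the rings $\Gamma$.
\item Let $f\in k[t]$ be irreducible, and call a $\Gamma$-module \emph{$f$-primary} if it has finite length and is killed by a power of $f$. If a finite object $Y$ has no non-zero $f$-primary summand, then every morphism between $f$-primary modules which factors through $Y$ is zero.
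\end{enumerate}
The image of the module $\Gamma$ is free of finite rank over $k[t,h^{-1}]$. All of this remains true if $h$ is replaced by a non-zero multiple.
\end{proposition}
\begin{proof}
Write $\overline\D=(S,\overline M,d)$. Up to equivalence, $S$ is a product of division rings $\Delta_i=Se_i$. Changing $d$ by an inner derivation does not change the category, so we may assume that $de_i=0$. Draw an arrow $i\to j$ if $e_j\overline Me_i\neq0$. We may treat each connected component of this quiver separately.

If there is no oriented cycle, then $d=0$, and twisted modules are modules over the tensor algebra of the dual of $\overline M$. This is a finite-dimensional hereditary algebra which is not wild, so Theorem \ref{thm_hereditary} gives all assertions. For (3), note that the indecomposable $f$-primary modules form a union of tubes.

Suppose that there is an oriented cycle without repeated vertices. Choose $0\neq w_i\in e_j\overline Me_i$ for each of its arrows $i\to j$, put $w=\sum w_i$, and choose a left linear map $\mu:\overline M\to S$ with $\mu(w_i)=e_j$. Then $a=(1\otimes\mu)\nabla$ is a natural $k$-linear operator on twisted modules. For $\lambda\in\overline k$, consider
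\[
X_\lambda=(S\otimes_kk(\lambda),\ d+\lambda w).
\]
Here $a=a_0+\lambda a_1$, and $a_1$ permutes the idempotents on the cycle. As $a_1$ is not nilpotent, infinitely many eigenvalues of $a$ occur when $\lambda$ varies. Hence infinitely many simple objects occur as composition factors of the $X_\lambda$.

A composition factor of $X_\lambda$ taken with its $k(\lambda)$-action has dimension at most $\dim_kS$ over $k(\lambda)$. Without this action, it is a sum of copies of one simple object. Thus there are infinitely many simple objects $S_1,S_2,\dots$ of bounded size whose dimension vectors are positive multiples of a single vector $\alpha$.

The Euler form $\dim_k\Hom-\dim_k\Ext^1$ is
\[
\langle\alpha,\beta\rangle=\sum_i\alpha_i\beta_i\dim_k\Delta_i-\sum_{i,j}\alpha_i\beta_j\dim_ke_j\overline Me_i.
\]
If $\langle\alpha,S_0\rangle\neq0$ for a finite simple object $S_0$, then $\Ext^1(S_i,S_0)\neq0$ for five of the $S_i\not\cong S_0$. The extensions of sums of these five objects by sums of copies of $S_0$ form the module category of a hereditary star with five arms \cite{Ri76}. This is excluded. Therefore $\langle\alpha,-\rangle=0$, and dually $\langle-,\alpha\rangle=0$. In other words,
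\[
\alpha_j=\sum_i\alpha_i\dim_{\Delta_j}e_j\overline Me_i,\qquad \alpha_i=\sum_j\alpha_j\dim_{\Delta_i}e_j\overline Me_i.
\]
It follows that $\alpha$ is constant, that the quiver is an oriented cycle, and that its bimodules are one-dimensional on both sides.

Let $E=S\oplus\overline M$, with the obvious left action and the right action $(s,m)r=(sr,mr+s\,dr)$. The $S$-linear maps $P\to P'\otimes_SE$ are the modules over a hereditary algebra $A$. Its graph is a cycle with trivial valuation or an edge with valuation $(2,2)$, so $A$ is tame. Twisted modules are those $A$-modules for which the composite $P\to P'\otimes_SE\to P'$ is invertible.

Take $A\to\Gamma$ as in Theorem \ref{thm_hereditary}(4). The objects $S_i$ meet infinitely many tubes, so the composite is invertible on $\Gamma$-modules supported at infinitely many points of the centre. Since $\Gamma$ is an Azumaya algebra away from finitely many points, the composite is invertible on $\Gamma[h^{-1}]$ for some $h\neq0$. Now Theorem \ref{thm_hereditary} applies as before.
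\end{proof}

\section{Regular Twisted Modules}\label{sec_regular}
In analogy with the regular subalgebras in \cite{RR}, we consider objects for which passing to the top loses no extensions.

\begin{definition}
A twisted module $X$ is \emph{left regular} if $C_L(X,Y)$ consists of boundaries for every $Y$, and \emph{right regular} if $C_L(Y,X)$ consists of boundaries for every $Y$. It is \emph{regular} if it has both properties and $C_L(X,X)=dC_J(X,X)$.
\end{definition}

Left regularity passes to direct sums and submodules, and right regularity passes to products and quotients. For submodules and quotients, this holds because elements of $C_L$ can be extended, respectively lifted.

\begin{proposition}\label{prop_split}
Let $X$ be a twisted module of finite size. Suppose that $\overline X=V\oplus V'$, where $V$ and $V'$ have no indecomposable summand in common, and that $V$ has a regular lift $\widetilde V$. Then $X\cong\widetilde V\oplus X'$ for some lift $X'$ of $V'$.
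\end{proposition}
\begin{proof}
We may write $P_X=P_{\widetilde V}\oplus P'$, compatibly with the decomposition of the top. Let $E\subseteq\End_R(P_X)$ be the preimage of $\End(\overline X)$, and let $I\subseteq E$ be the preimage of its radical. By Theorem \ref{thm_endofinite}, the ideal $I$ is nilpotent and contains the off-diagonal blocks of $E$. It also contains all small maps.

Let $\nabla'$ be the compression of $\nabla_X$ to $P'$, and put $\nabla_0=\nabla_{\widetilde V}\oplus\nabla'$. Then $\nabla_X=\nabla_0+w$, where $w\in C_L(X,X)$ has zero $(P',P')$-block. Applying regularity to the other three blocks, we find $\varphi\in I$ with $w=\nabla_0\varphi-\varphi\nabla_0$. Therefore
\[
(1+\varphi)\nabla_X(1+\varphi)^{-1}=\nabla_0+\varphi w(1+\varphi)^{-1}.
\]
We replace $\nabla_X$ by this conjugate, which has the same top, and absorb the new $(P',P')$-block into $\nabla'$. If $w$ lies in the $E$-bimodule $I^nC_L(X,X)$, then its successor lies in $I^{n+1}C_L(X,X)$. After finitely many steps, $w=0$.
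\end{proof}

\begin{lemma}\label{lemma_test}
Let $U$ be a commutative artinian $W$-algebra which is free over $W$, and let $X$ be a finite twisted module over $U$. Then left and right regularity of $X$ over $U$ can be tested on finite twisted modules $Y$ over $U$. In particular, duality interchanges the two properties.
\end{lemma}
\begin{proof}
We write $R$ and $M$ for $R\otimes U$ and $M\otimes U$.

Suppose that $w\in C_L(X,Y)$ is not a boundary. Let $I$ be a finitely generated injective cogenerator for $U$. Choose a $U$-linear map $\lambda:C^1(X,Y)\to I$ which kills the boundaries but not $w$. Since $C^1(X,Y)=P_Y\otimes_R\Hom_R(P_X,M)$, the map $\lambda$ is adjoint to a map from $P_Y$ to a finitely generated $R$-module. This map factors through a split surjection $\pi:P_Y\to P'$ with $P'$ finitely generated. Hence $\lambda(c)=\lambda'(\pi c)$ for some $\lambda'$. Let $\iota$ be a section of $\pi$, and let $Y'$ be the compression. For $\varphi\in C^0(X,Y')$, we have $d\varphi=\pi\,d(\iota\varphi)$, so $\lambda'(d\varphi)=0$. Thus $\pi w\in C_L(X,Y')$ is not a boundary.

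For right regularity, assume the condition for finite objects and let $w\in C_L(Y,X)$. Write $P_Y$ as a direct sum of finitely generated modules. Given a finite subsum $P''$, choose a finite subsum $P'\supseteq P''$ with $\nabla_YP''\subseteq P'\otimes_RM$. The hypothesis, applied to the compression to $P'$, yields $\varphi\in C^0(Y,X)$ with $d\varphi=w$ on $P''$. The set of all such $\varphi$ is a closed coset in $C^0(Y,X)$. This module is a product of modules of finite length, and hence linearly compact. So the cosets have a common element.
\end{proof}

\section{One-parameter Families}\label{sec_families}
In this section, we show that the modules over the rings $\Gamma$ in Proposition \ref{prop_top} have regular lifts, apart from finitely many tubes.

\subsection{Lattices}
Let $O=W[t,h^{-1}]$ with $h$ monic. To \emph{shrink} $O$ means to replace $h$ by a monic multiple. A \emph{lattice} is a finite twisted module $\Y$ over $O$. We write $\Y_F=\Y\otimes_OF$.

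The letters $g,g'$ denote elements of $O\setminus\m O$. Then $O/g$ is the quotient of $W[t]$ by a monic polynomial, and $\Y/g$ is a finite twisted module for $\D$. By a \emph{prime}, we mean a monic $f\in W[t]$ which is irreducible modulo $\m$ and not invertible in $O$. There are infinitely many primes modulo $\m$, even if $k$ is finite.

Write $s=t\otimes1$ and $t=1\otimes t$ in $O\otimes O$. For lattices $\Y,\Y'$, let $\K^\bullet$ be the complex $C^\bullet(\Y\otimes O,O\otimes\Y')$ over $O\otimes O$, with its subgroups $\K_J$ and $\K_N$. Then $\K^\bullet/(s-t)$ is the complex $C^\bullet(\Y,\Y')$ over $O$. The residue pairing identifies $O/g$ with its $W$-dual. It therefore gives an identification
\begin{equation}\label{eq_two}
C^\bullet(\Y/g,\Y'/g')=\K^\bullet/(g(s),g'(t))
\end{equation}
of complexes for $\D$, and likewise for $C_J$ and $C_N$. For monic $f$ and $a\leq b$, restriction along the inclusion $f^{b-a}:\Y/f^a\to\Y/f^b$ corresponds to the canonical projection on the right-hand side. Similarly, $(\Y/g)^\vee\cong\Y^\vee/g$, and duality interchanges inclusions and projections.

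Now suppose that $\D$ is not wild, and fix one of the rings $\Gamma$ of Proposition \ref{prop_top}. The image of the module $\Gamma$ in $\Tw\overline\D$ is finitely generated and torsion-free over $R/J\otimes O$, hence projective. We lift it to a lattice $\Y$. Whenever we shrink $O$, we localize $\Gamma$ and $\Y$ accordingly. The top of $\Y$ has endomorphism ring $\Gamma$, and for every prime $f$ the following holds:
\begin{itemize}
\item[(H)] The morphisms from the top of $\Y/f^a$ to the top of $\Y/f^b$ are those induced by $\Gamma f^{\max(b-a,0)}$.
\end{itemize}
The dual lattice also satisfies (H), with $\Gamma^{\op}$ in place of $\Gamma$.

\subsection{A criterion for wildness}
This subsection uses no property of $\Y$ other than (H). Let $N\subseteq L$ be a sub-bimodule with $JN=NJ=0$, let $f$ be a prime, and put $X_b=\Y/f^b$. For a finite twisted module $Y$, put
\[
C=C_N(X_{10},Y).
\]
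Since $NJ=0$, the elements of $C$ factor through the top of $X_{10}$, so $C$ is a right $\Gamma$-module. For $b\leq10$, restriction identifies $C_N(X_b,Y)$ with $C/Cf^b$. Let $B_b\subseteq C$ consist of the elements whose restriction to $X_b$ is a boundary, and set
\[
B=\sum_{i=1}^5B_{2i}\,\Gamma f^{5-i}.
\]

\begin{lemma}\label{lemma_star}
Suppose that every composite of morphisms $\overline X_a\to\overline Y\to\overline X_b$ with $a,b\leq10$ is zero, and that $Cf^5\not\subseteq B$. Then $\D$ is wild.
\end{lemma}
\begin{proof}
Let $Z=Y\oplus X_2\oplus X_4\oplus X_6\oplus X_8\oplus X_{10}$, with idempotents $\eps_0,\dots,\eps_5$. For $1\leq i\leq5$, put
\[
V_i=Cf^i/Cf^{2i}\subseteq C_N(X_{2i},Y).
\]
By (H), precomposition with a morphism $\overline X_{2i}\to\overline X_{2j}$ maps $V_j$ into the image of $Cf^j$ if $j\geq i$, and into the image of $Cf^{2i-j}$ if $j<i$. Hence
\begin{equation}\label{eq_arms}
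V_i\End(\overline X_{2i})\subseteq V_i,\qquad V_j\Hom(\overline X_{2i},\overline X_{2j})\subseteq V_if\quad\text{for }j\neq i.
\end{equation}

Define $M_0=C_N(Z,Z)$ and, recursively,
\[
R_n=\{\varphi\in C^0(Z,Z):d\varphi\in M_n\},\qquad M_{n+1}=\sum_iR_nV_iR_n.
\]
Then $(R_0,M_0,d)$ is a reduction of $\D$. Moreover, $(R_{n+1},M_{n+1},d)$ is the reduction of $(R_n,M_n,d)$ at $M_{n+1}$ and the twisted module $(R_n,d)$. The sequence decreases, so it stabilizes at some $\D'=(R',M',d)$ with $M'=\sum_iR'V_iR'$.

The ring $R'$ contains all $\eps_i$, and its elements induce morphisms of tops. For $i,j\geq1$, we obtain
\[
\eps_0M'\eps_i=V_i,\qquad\eps_jM'\eps_i=\eps_jR'\eps_0V_i,\qquad\eps_0M'\eps_0=\sum_jV_j\,\eps_jR'\eps_0.
\]
Let $J'=\rad R'$ and $J_i=\eps_iJ'\eps_i$. For $i\geq1$ and $j\neq i$, the elements of $\eps_iR'\eps_jR'\eps_i$ act on $\overline X_{2i}$ as multiples of $f$. Thus all off-diagonal blocks of $R'$ lie in $J'$.

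Let $\varphi\in C^0(X_b,Y)$ with $d\varphi\in C_N(X_b,Y)$. By hypothesis, $\eps_jR'\eps_0\varphi$ consists of small maps for $j\geq1$. As $NJ=0$, this gives
\begin{equation}\label{eq_feedback}
(\eps_0M'\eps_0)\varphi=0.
\end{equation}
In particular, $r\,d\varphi=d(r\varphi)$ for $r\in\eps_0R'\eps_0$. So the groups $B_b$ are stable under $\eps_0R'\eps_0$, and
\[
\Theta=(Cf^5+B)/B
\]
is a non-zero $\eps_0R'\eps_0$-$\Gamma$-bimodule. We have $Cf^6\subseteq B_2f^4\subseteq B$. Therefore multiplication by $f^{5-i}$ induces a surjection $V_i\to\Theta$, which kills $V_if$ and all boundaries in $V_i$.

Let $L'=J'M'+M'J'+dJ'$. By \eqref{eq_arms} and \eqref{eq_feedback},
\[
\eps_0L'\eps_i\subseteq J_0V_i+V_iJ_i+V_if+\bigl(V_i\cap dC^0(X_{2i},Y)\bigr).
\]
Hence $\eps_0(M'/L')\eps_i$ maps onto $\Theta/(J_0\Theta+\Theta J_i)$. Choose a primitive idempotent $e\in\eps_0R'\eps_0$ with $e(\Theta/J_0\Theta)\neq0$. Since $J_i$ is nilpotent, we get $e(M'/L')\eps_i\neq0$ for all five $i$.

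The idempotents $\eps_0,\dots,\eps_5$ are orthogonal and central in $R'/J'$. So $M'/L'$ has a quotient bimodule whose arrows form a star with five arms. The corresponding quotient of the top of $\D'$ is strictly wild.
\end{proof}

\subsection{Existence of regular lifts}
We keep the assumption that $\D$ is not wild, and the lattice $\Y$ chosen above. We first compare the family with itself.

\begin{proposition}\label{prop_self}
After shrinking $O$, the complex $\K^\bullet$ of the pair $(\Y,\Y)$ satisfies $\K_L=d\K_J$. Consequently:
\begin{enumerate}
\item $C_L(\Y/g,\Y/g')=dC_J(\Y/g,\Y/g')$ for all $g,g'$.
\item The endomorphism ring of $\Y$ over $O$ maps onto $\Gamma$ with nilpotent kernel.
\end{enumerate}
\end{proposition}
\begin{proof}
The consequences follow from \eqref{eq_two} and by setting $s=t$, respectively. We prove the first assertion by induction on $\ell(\D)$. For $\ell(\D)\leq1$, it is Lemma \ref{lemma_basic}(3). Otherwise, let $N$ be the last non-zero term $\sum_{a+b=i}J^aMJ^b$. Then $N\subseteq L$ and $JN=NJ=0$. By Remark \ref{remark_wild} and induction, we may assume the proposition for $\D/N$.

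Thus $Q=\K_L/d\K_J$ is a quotient of $\K_N$. In particular, it is a finitely generated module over $k[s,t,h(s)^{-1},h(t)^{-1}]$. If a non-zero polynomial in $s$ kills $Q$, we shrink $O$ and are done.

Otherwise, the support of $Q$ contains an irreducible curve on which $s$ is transcendental. Let $A$ be its coordinate ring. There are a linear map $Q\to A$ and a maximal ideal $\mathfrak n\subseteq A$ at which this map is surjective. Choose primes $f,f'$ with $f(s),f'(t)\in\mathfrak n$, taking $f=f'$ if they agree modulo $\m$. Put $E=A_{\mathfrak n}/f(s)^{10}$, and choose $a$ with $f'(t)^aE=0$. Then $Q\to E$ is onto, and $f(s)^5E\neq f(s)^6E$.

Let $Y=\Y/(f')^{a+20}$, and let $p:Y\to\Y/(f')^a$ be the projection. For $b\leq10$, a morphism $\overline X_b\to\overline Y$ is zero if $f\neq f'$, and has image in $f^{a+10}\overline Y$ if $f=f'$. In either case, it is killed by $p$ and by every morphism to $\overline X_{b'}$ with $b'\leq10$. So the first hypothesis of Lemma \ref{lemma_star} holds. By \eqref{eq_two}, we have a surjection
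\[
\theta:C\xrightarrow{\ p\ }C_N(X_{10},\Y/(f')^a)\longrightarrow Q/(f(s)^{10},f'(t)^a)Q\longrightarrow E.
\]

Let $c\in B_b$ restrict to $d\varphi$ on $X_b$, and let $\gamma\in\Gamma$. By (2) for $\D/N$, we can lift $\gamma$ to an $O$-linear map $\psi$ with $d\psi\in C_N$. The map $p\varphi$ is small, so $p\varphi\,d\psi=0$ by \eqref{eq_small}. Therefore
\[
p\,(d\varphi)\psi=d(p\varphi\psi)\in dC_J.
\]
This shows that $\theta(B_b\Gamma)\subseteq f(s)^bE$, and hence $\theta(B)\subseteq f(s)^6E$. On the other hand, $\theta(Cf^5)=f(s)^5E$. By Lemma \ref{lemma_star}, $\D$ is wild, a contradiction.
\end{proof}

From now on, we assume that $O$ has been shrunk as in Proposition \ref{prop_self}.

\begin{lemma}\label{lemma_lifts}
Suppose that $\Y_F$ is left and right regular over $F$. Then, after shrinking $O$, the following holds. If $V$ is a $\Gamma$-module of finite length or the generic module $H$, then $V$ has a lift $\widetilde V$ such that every direct sum of copies of $\widetilde V$ is regular. If $V$ has finite length, then $\widetilde V$ is both a submodule and a quotient of a finite direct sum of copies of some $\Y/g$.
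\end{lemma}
\begin{proof}
We first claim that, after shrinking $O$, every $\Y/g$ is left regular over $O/g$. Suppose not. Then for every monic $q\in W[t]$ there are an element $g_q$ with $q$ invertible in $O/g_q$, a twisted module $Y_q$ over $O/g_q$, and an $O$-linear $w_q\in C_L(\Y,Y_q)$ which is not a boundary over $O$. Consider
\[
Y=\varinjlim_q\prod_{q\mid q'}Y_{q'}.
\]
Its underlying module is projective over $R$, and every monic polynomial acts invertibly on it. Hence $Y$ is a twisted module over $F$. The complex $C^\bullet(\Y,-)$ over $O$ commutes with products and filtered colimits. So $(w_q)_q$ defines an element of $C_L(\Y_F,Y)$ which is not a boundary over $F$. This contradiction proves the claim. Applying it to $\Y^\vee$ and using Lemma \ref{lemma_test}, we may also assume that every $\Y/g$ is right regular over $O/g$.

Let $U$ be $F$ or $O/g$, and put $\Y_U=\Y\otimes_OU$. For $Y\in\Tw\D$, both $Y\otimes U$ and $\Hom_W(U,Y)$ are twisted modules over $U$. For the latter, projectivity follows from Section \ref{sec_notation} if $U=F$, and from the residue pairing if $U=O/g$. By adjunction, $\Y_U$ is left and right regular in $\Tw\D$. For any set $I$, the pure submodule $U^{(I)}\subseteq U^I$ is a direct summand, so $\Y_U^{(I)}$ is a summand of $\Y_U^I$. Thus $\Y_U^{(I)}$ is left and right regular as well.

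By Proposition \ref{prop_self}(2), idempotents lift, so $H$ lifts to a summand $\widetilde H$ of $\Y_F$. If $V$ has finite length, choose a projective resolution $0\to Q\to\Gamma^n\to V\to0$. By the same proposition, the inclusion lifts to a morphism of lattices $\alpha:\Y'\to\Y^n$, where $\Y'$ is a summand of a power of $\Y$. By Lemma \ref{lemma_basic}(2), $\alpha$ is split injective over $R$ and becomes invertible over $F$. Hence there are a morphism $\beta$ and an element $g$ with $\alpha\beta=g$ and $\beta\alpha=g$. The cokernel $\widetilde V$ of $\alpha$ is a lift of $V$. It is a quotient of $\Y^n/g$, and $\beta$ makes it a submodule of $\Y'/g$.

In both cases, $X=\widetilde V^{(I)}$ is therefore left and right regular. Moreover, there is a surjective morphism $p:\Y^{(I')}\to X$ for some set $I'$. Any $w\in C_L(X,X)$ can be written as $pw'$ with $w'\in C_L(X,\Y^{(I')})$, and $w'=d\psi$ by left regularity. The top of $\psi$ is a homomorphism from a torsion or divisible $\Gamma$-module to a free one, so it vanishes. Hence $w=d(p\psi)\in dC_J(X,X)$.
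\end{proof}

\begin{theorem}\label{thm_regular}
If $\D$ is not wild, then $\Y_F$ is left and right regular over $F$. In particular, the conclusion of Lemma \ref{lemma_lifts} holds.
\end{theorem}
\begin{proof}
We use induction on $\ell(\D)$. The case $\ell(\D)\leq1$ is again Lemma \ref{lemma_basic}(3). Let $N$ be as in the proof of Proposition \ref{prop_self}, and assume the theorem for $\D/N$. We shrink $O$ so that the conclusion of Lemma \ref{lemma_lifts} holds for $\D/N$. Applying Proposition \ref{prop_split} to the $f$-primary part of a top, and using Proposition \ref{prop_top}(3), we obtain:
\begin{itemize}
\item[(S)] For every prime $f$, every finite object of $\Tw(\D/N)$ is of the form $X'\oplus Y_0$, where $X'$ is a submodule and a quotient of a power of some $\Y/g$, and all composites $\overline X_a\to\overline Y_0\to\overline X_b$ vanish.
\end{itemize}
The argument below uses only (H), (S), Proposition \ref{prop_self} and the left regularity of $\Y_F$ modulo $N$. All of these also hold for $\Y^\vee$ and $\D^{\op}$. By Lemma \ref{lemma_test}, it is therefore enough to prove left regularity, and to test it on finite twisted modules over $F$.

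Suppose that it fails. After shrinking $O$, there are a lattice $\Y'$ and an $O$-linear $w\in C_L(\Y,\Y')$ which does not become a boundary over $F$. By induction, and after shrinking again, we may assume that $w\in C_N(\Y,\Y')$. Let $E$ be the cokernel of $d$ in the complex $C^\bullet(\Y,\Y')$ over $O$. The class $[w]\in E$ is killed by $\m$ and is non-zero over $F$, so it generates a submodule isomorphic to $O/\m O$. The module $E/O[w]$ has finitely many associated primes. We can thus choose a prime $f$ which is not a zero divisor on it. Then
\begin{equation}\label{eq_deep}
f^5[w]\notin f^6E.
\end{equation}

Put $Y=\Y'/f^{10}$. Setting $s=t$ in \eqref{eq_two} gives maps
\[
\theta_b:C^1(X_b,Y)\to E/f^bE\qquad(b\leq10).
\]
They are $O$-linear, compatible with restriction, and zero on boundaries. Moreover, $\theta_{10}(C_N(X_{10},Y))$ contains the class of $w$.

Decompose $Y$ modulo $N$ as in (S), and equip the two summands of $P_Y$ with the compressed connections. We denote the resulting objects of $\Tw\D$ again by $X'$ and $Y_0$. Then
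\[
\nabla_Y=(\nabla_{X'}\oplus\nabla_{Y_0})+u
\]
for some off-diagonal $u\in C_N(Y,Y)$.

We claim that $\theta_b$ vanishes on $C_N(X_b,X')\subseteq C_N(X_b,Y)$. By (S), there is $q\in C^0((\Y/g)^n,Y)$ with image $P_{X'}$ and $dq\in C_N$. Any $c\in C_N(X_b,X')$ is of the form $qc'$ with $c'\in C_N(X_b,(\Y/g)^n)$. By Proposition \ref{prop_self}(1), $c'=d\varphi$ for a small map $\varphi$. Since $(dq)\varphi=0$, we get $c=d(q\varphi)$, which proves the claim.

It follows that the class of $w$ lies in the image under $\theta_{10}$ of $C=C_N(X_{10},Y_0)$. It also follows that $\theta_b$ kills the boundaries in $C^1(X_b,Y_0)$. Indeed, for $\varphi\in C^0(X_b,Y_0)$, the differentials computed in $Y$ and in $Y_0$ differ by $u\varphi\in C_N(X_b,X')$.

Now form $B_b$ and $B$ for $Y_0$. By Proposition \ref{prop_self}(2), $B_b\Gamma=B_b$. Hence $\theta_{10}(B)\subseteq f^6E/f^{10}E$, and \eqref{eq_deep} gives $Cf^5\not\subseteq B$. By (S) and Lemma \ref{lemma_star}, $\D$ is wild, a contradiction.
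\end{proof}

\section{Proof of the main result}\label{sec_proof}
In this section, we combine the regular lifts with the reductions of Section \ref{sec_reduction}.

\begin{theorem}\label{thm_tame}
Suppose that $\D$ is not wild, and let $n\geq0$. Then there are only finitely many generic twisted modules $X$ of size at most $n$, up to isomorphism. For each of them, $\End(X)/\rad\End(X)$ is the endomorphism ring of the generic module of a tame hereditary algebra.
\end{theorem}
\begin{proof}
We argue for all $\D$ at once, by lexicographic induction on $(n,\ell(\D))$. If $n=0$ or $\ell(\D)=0$, there are no such objects. Otherwise, localize each of the finitely many rings $\Gamma$ so that the conclusion of Lemma \ref{lemma_lifts} holds. This is possible by Theorem \ref{thm_regular}. Let $X$ be generic of size at most $n$. Then $\overline X$ is a direct sum of copies of finitely many indecomposable objects of size at most $n$.

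Suppose first that one of them, say $V$, is generic or is a module of finite length over some $\Gamma$. We apply Proposition \ref{prop_split} to the sum of all copies of $V$ in $\overline X$. Since $X$ is indecomposable, we get $X\cong\widetilde V$. As $X$ is not finite, $V$ is one of the finitely many generic objects $H$. By regularity, $\End(X)\to\End(H)$ is onto, and its kernel is nilpotent. Proposition \ref{prop_top}(1) now gives the assertion on $\End(X)$.

In the remaining case, Proposition \ref{prop_top} shows that all indecomposable summands of $\overline X$ belong to a finite set of finite objects which is independent of $X$. It suffices to treat those $X$ for which a given subset occurs. Let $Z_1,\dots,Z_r$ be lifts of its members, and put $Z=\bigoplus Z_j$ and $N=JM+MJ$. By Lemma \ref{lemma_basic}, the functor $\Tw(\D/N)\to\Tw\overline\D$ is full and reflects isomorphisms. Hence, modulo $N$, the object $X$ lies in $\Add Z$, and each $Z_j$ is indecomposable of the same size as its top.

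By Proposition \ref{prop_reduction}, $X\cong\Phi X'$ for a generic twisted module $X'$ over the reduction $\D'$ at $(N,Z)$. This reduction is not wild, $\End(X')\cong\End(X)$, and all $n_j$ in \eqref{eq_size} are positive. If some $\overline Z_j$ has size greater than one, then $\size(X')<n$, and the induction hypothesis applies.

Otherwise, each $\overline Z_j$ has size one. Its socle is non-zero and stable under endomorphisms, so $\overline Z_j$ is semisimple, and hence simple. By Schur's lemma, $J'=\rad R'$ consists of small maps. Thus \eqref{eq_small} gives
\[
(J')^aM'(J')^b\subseteq C_{J^aNJ^b}(Z,Z).
\]
Therefore $\ell(\D')<\ell(\D)$, and the induction hypothesis applies again.
\end{proof}

\begin{theorem}\label{thm_main}
For an Artin algebra $\Lambda$, the following are equivalent:
\begin{enumerate}
\item $\Lambda$ is generically tame.
\item $\Lambda$ is not generically wild.
\item For every generic $\Lambda$-module $G$, the division ring $\End(G)/\rad\End(G)$ is isomorphic to the endomorphism ring of the generic module of a tame hereditary algebra.
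\end{enumerate}
If $\Lambda$ is an Artin $W$-algebra, these conditions hold if and only if $\D_\Lambda$ is not wild.
\end{theorem}
\begin{proof}
We may assume that $\Lambda$ is an Artin $W$-algebra. If $\D_\Lambda$ is not wild, then (1) and (3) hold by Theorem \ref{thm_tame} and Lemma \ref{lemma_presentations}. Condition (3) implies (2), since the division rings in question are finite-dimensional over their centres and $\rad\End(G)$ is nilpotent. If $\D_\Lambda$ is wild, then (1) and (2) fail by Proposition \ref{prop_wild} and Lemma \ref{lemma_presentations}, and hence so does (3).
\end{proof}

\section{Separable Field Extensions}\label{sec_fields}
Generic wildness is defined by a module of infinite length, whereas wildness of $\D_\Lambda$ is witnessed by finitely many finite objects. This gives the following consequence, which should be compared with \cite{Kasjan, Perez}.

\begin{corollary}
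Let $\Lambda$ be a finite-dimensional algebra over a field $k$, and let $K/k$ be a separable algebraic extension. Then $\Lambda$ is generically tame if and only if $\Lambda\otimes_kK$ is. In particular, if $k$ is perfect, then $\Lambda$ is generically tame if and only if $\Lambda\otimes_k\overline k$ is tame.
\end{corollary}
\begin{proof}
Reductions, radicals and morphism spaces of finite objects commute with separable field extensions. If $A$ is wild hereditary, then $A\otimes_kK$ is hereditary, and it has a wild block because its Euler form takes a negative value. Every finite-dimensional $A\otimes_kK$-module is a summand of an induced module, so a fully faithful exact functor on $\modu A$ remains fully faithful after extending scalars. Hence, if $\D_\Lambda$ is wild, then so is $\D_{\Lambda\otimes_kK}$.

Conversely, suppose that $\D_{\Lambda\otimes_kK}$ is wild. The reductions, the quotient, the hereditary algebra with its primitive idempotents, and the tensor functor which witness this are all defined over a finite subextension $K'$. They witness wildness over $K'$ as well. By Theorem \ref{thm_main}, there is a generic $\Lambda\otimes_kK'$-module $G$ such that $\End(G)$ is not PI. It has finite endolength over $\Lambda$, and by separability it is a summand of $G\otimes_kK'$. By Theorem \ref{thm_endofinite}, it is then a summand of $G'\otimes_kK'$ for some indecomposable $\Lambda$-module $G'$ of finite endolength. Thus $\End(G)$ is a corner of $\End(G')\otimes_kK'$, so $\End(G')$ is not PI, and $\Lambda$ is generically wild.

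The first assertion now follows from Theorem \ref{thm_main}. The second follows from the first and \cite{CB91b}.
\end{proof}

The example in the introduction shows that separability cannot be omitted.

\begin{thebibliography}{99}
\bibitem{BGL} D. Baer, W. Geigle and H. Lenzing, \emph{The preprojective algebra of a tame hereditary Artin algebra}, Comm. Algebra 15 (1987).
\bibitem{BPS} R. Bautista, E. P\'erez and L. Salmer\'on, \emph{On generically tame algebras over perfect fields}, Adv. Math. 231 (2012).
\bibitem{BD} V. I. Bekkert and Yu. A. Drozd, \emph{Tame--wild dichotomy for derived categories}, arXiv:math/0310352.
\bibitem{CB88} W. Crawley-Boevey, \emph{On tame algebras and bocses}, Proc. London Math. Soc. 56 (1988).
\bibitem{CB91a} W. Crawley-Boevey, \emph{Regular modules for tame hereditary algebras}, Proc. London Math. Soc. 62 (1991).
\bibitem{CB91b} W. Crawley-Boevey, \emph{Tame algebras and generic modules}, Proc. London Math. Soc. 63 (1991).
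\bibitem{CB92} W. Crawley-Boevey, \emph{Modules of finite length over their endomorphism rings}, in: Representations of algebras and related topics, London Math. Soc. Lecture Note Ser. 168, Cambridge Univ. Press, 1992.
\bibitem{CB93} W. Crawley-Boevey, \emph{Matrix reductions for Artinian rings, and an application to rings of finite representation type}, J. Algebra 157 (1993).
\bibitem{DR} V. Dlab and C. M. Ringel, \emph{Indecomposable representations of graphs and algebras}, Mem. Amer. Math. Soc. 6 (1976), no. 173.
\bibitem{Drozd} Yu. A. Drozd, \emph{Tame and wild matrix problems}, Amer. Math. Soc. Transl. 128 (1986).
\bibitem{DG} Yu. A. Drozd and G.-M. Greuel, \emph{Tame-wild dichotomy for Cohen--Macaulay modules}, Math. Ann. 294 (1992).
\bibitem{Kasjan} S. Kasjan, \emph{Base field extensions and generic modules over finite dimensional algebras}, Arch. Math. 77 (2001).
\bibitem{Perez} E. P\'erez, \emph{On semigeneric tameness and base field extension}, Glasg. Math. J. 58 (2016).
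\bibitem{Ri76} C. M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra 41 (1976).
\bibitem{Ri79} C. M. Ringel, \emph{Infinite dimensional representations of finite dimensional hereditary algebras}, Symposia Math. 23 (1979).
\bibitem{RS} C. M. Ringel and M. Schmidmeier, \emph{Submodule categories of wild representation type}, J. Pure Appl. Algebra 205 (2006).
\bibitem{RR} A. Rodriguez Rasmussen, \emph{Uniqueness up to inner automorphism of regular exact Borel subalgebras}, arXiv preprint, 2024.
\end{thebibliography}
\end{document}
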